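# The threshold ν^{1/3} for two-dimensional Couette flow is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sobolev perturbations of Couette flow on $\mathbb T\times\mathbb R$ of size $\varepsilon_0\nu^{1/3}$ are known to obey inviscid damping estimates uniformly in the viscosity $\nu$. We prove that these estimates fail, in every Sobolev space, at size $C\nu^{1/3}|\log\nu|^6$. We also prove that the Gevrey-$1/s$ threshold exponent $(1-2s)/(3-3s)$ of Li, Masmoudi and Zhao is sharp for $0<s<1/7$.

## 1. Introduction

A perturbation of the Couette flow $(y,0)$ on $\mathbb T\times\mathbb R$ solves
$$\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=(u^x,u^y)=\nabla^\perp\Delta^{-1}\omega. \tag{1.1}$$
For $0\le s\le 1/2$, $\lambda>0$ and $\sigma\ge0$, set
$$\mathcal N(\omega)=\|e^{\lambda|\nabla|^s}\langle\nabla\rangle^\sigma\omega\|_{L^2}+\|u\|_{L^2},\qquad \beta(s)=\frac{1-2s}{3-3s}.$$
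The case $s=0$ is the Sobolev space $H^\sigma$, with $\beta=1/3$.

### Previous results

The best known stability theorem is the following. For integers $\sigma\ge11$ and small $\nu$, if $\mathcal N(\omega_{in})\le\varepsilon_0\nu^{\beta(s)}$, then for all $t$
$$t^2\|u^y(t)\|_{L^2}\le C\mathcal N(\omega_{in}),\qquad \|\omega(t,x+ty+\Phi(t,y),y)\|_{H^\sigma}\le C\mathcal N(\omega_{in}). \tag{1.2}$$
Here $\Phi=\int_0^te^{\nu(t-\tau)\partial_y^2}\bar u^x(\tau)\,d\tau$, and the bar denotes the average in $x$.

For $s=0$ and $\sigma\ge40$ this is due to Masmoudi and Zhao [MZ]; see also Wei and Zhang [WZ]. The general statement is due to Li, Masmoudi and Zhao [LMZ1], who list the optimality of both the Sobolev and the Gevrey exponents as open. The recent summary in [LSZ] records these exponents as upper bounds.

The closest instability results concern other regimes.

- The exponent $1/2$ is sharp for rough vorticity, in $H^1_xL^2_y$ [LMZ2].
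- For $\nu=0$, Deng and Masmoudi [DM] proved instability below Gevrey-2 regularity. Deng and Zillinger [DZ] studied the underlying linear echo chains.
- Zhao and Zi [ZZ] recently proved that the analogous Sobolev exponent $1/3$ is sharp for the Vlasov–Poisson–Landau equation.

### The new result

**Theorem.** Let $0\le s<1/7$, $\lambda>0$ and $\sigma\ge0$. For every sufficiently small $\nu>0$ there are a real datum $\omega_{in}$ with compactly supported Fourier transform and a time $t_\nu\asymp\nu^{-1/3}|\log\nu|^{-2}$ such that
$$\mathcal N(\omega_{in})\le C\nu^{\beta(s)}|\log\nu|^6,\qquad t_\nu^2\|u^y(t_\nu)\|_{L^2}\ge c\,\nu^{\frac{5s}{3-3s}}|\log\nu|^{-20}.$$
Moreover, $\sup_{t\le t_\nu}\|\omega(t,x+ty+\Phi,y)\|_{H^{11}}\to\infty$ as $\nu\to0$.

Since $5s<1-2s$, both estimates in (1.2) become false if $\beta(s)$ is replaced by any smaller exponent. Thus **the threshold exponent for (1.2) is exactly $1/3$ in $H^\sigma$ for integers $\sigma\ge11$, and exactly $\beta(s)$ for $0<s<1/7$.** In the Sobolev case the damping estimate fails by a factor $\nu^{-1/3}$, up to logarithms.

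The theorem concerns stability in the sense of (1.2). The norm $\|\omega\|_{L^2}$ never grows, and we make no claim about weaker, time-integrated damping estimates. The range $1/7\le s<1/2$ is not settled here.

### Method

We start from the key idea of Bedrossian, Germain and Masmoudi's work above the three-dimensional threshold [BGM], which builds on [BM]. Resonant and non-resonant frequencies are measured with unbalanced weights, so that a large echo is paid for only once per critical time. There this idea gives upper bounds. We use an integrated form of it (Lemma 3) to obtain a lower bound.

1. The unbalanced estimate shows that the linearized propagator grows slowly as a holomorphic function of the amplitudes of the background waves.
2. One of its Taylor coefficients is an explicit echo chain, and is large. A Markov-type inequality then forces growth for some real amplitudes.
3. The chain uses tiny auxiliary waves of high $x$-frequency. They keep the packet near resonance, where viscosity is weak. This is what reaches $\beta(s)$ when $s>0$.
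4. A variant of Grenier's expansion [Gr], which does not need matching upper and lower growth rates, gives the nonlinear result.

## 2. Setup

### Parameters

Define $T$ by $\nu T^3L^6=1$, where $L=\log T$. Let $\ell$ be the power of $2$ in $[L^4,2L^4)$. Let $K$ be the smallest power of $2$ with
$$K\ge4L^4,\qquad K\ge2\lambda(2KT)^s. \tag{2.1}$$
Then $K\asymp L^4$ if $s=0$, and $K\asymp T^{s/(1-s)}$ if $s>0$. Since $s<1/7$,
$$K\le T^{1/6-\delta}\quad\text{for some }\delta>0. \tag{2.2}$$
With a large absolute constant $G$, fixed in Section 5, put
$$a=GK/T,\qquad \eta=KT,\qquad t_0=T^{5/6}.$$
Implicit constants in Sections 2–5 are independent of $G$. The notation $o(\cdot)$ refers to $\nu\to0$ with $G$ fixed.

### The equation in Fourier variables

Write $\zeta=(k,\xi)\in\mathbb Z\times\mathbb R$ and $|\zeta|=|k|+|\xi|$. Integrals in $\zeta$ include the sum in $k$. Put
$$p=p_t(\zeta)=\big(k^2+(\xi-kt)^2\big)^{1/2}.$$
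For $k\ne0$,
$$\int_{\mathbb R}p^{-2}dt=\frac{\pi}{k^2},\qquad \int_0^T\frac{|k|}{p}\,dt\lesssim L. \tag{2.3}$$

Write $\omega(t,x+ty,y)=\int\hat f(t,\zeta)e^{i(kx+\xi y)}d\zeta$. We work with $f=\varkappa\hat f$, where $\varkappa=1/|\xi|$ on $\{k=0,|\xi|<1\}$ and $\varkappa=1$ elsewhere. The norm $\|f\|=\|f\|_{L^2_\zeta}$ is equivalent to $\|\omega\|_{L^2}+\|u\|_{L^2}$. We call $f$ *real* if $\omega$ is real.

Equation (1.1) becomes $\partial_tf+\nu p^2f=B(f,f)$, where
$$B(f,g)(\zeta)=\int_{\zeta_1+\zeta_2=\zeta}b\,f(\zeta_1)g(\zeta_2),\qquad b=\frac{\varkappa(\zeta)}{\varkappa(\zeta_1)\varkappa(\zeta_2)}\,\frac{\xi_1k_2-k_1\xi_2}{p_1^2}.$$
The determinant $\xi_1k_2-k_1\xi_2$ is unchanged by $\xi_i\mapsto\xi_i-k_it$ and by $\zeta_2\mapsto\zeta$. Hence
$$|b|\lesssim\begin{cases}|k_1|\langle p_2\rangle p_1^{-2}+|k_2|p_1^{-1},&k_1\ne0,\\ |k_2|/\langle\xi_1\rangle,&k_1=0,\\ \langle\xi\rangle|k_1|p_1^{-2},&k=0.\end{cases} \tag{2.4}$$
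In the first two lines, $(k_2,p_2)$ may be replaced by $(k,p)$.

### Function spaces

On an interval $I=[\tau,\tau']\subset[0,T]$, define
$$D_w(\zeta)=\sup_I|w|+\int_I(\nu p^2+\nu^{1/2}|k|)|w|\,dt,\qquad \|w\|_X=\|D_w\|,\qquad \|h\|_Y=\Big\|\int_I|h|\,dt\Big\|.$$
Elements of $X$ are continuous in $t$ for almost every $\zeta$. Note that $\|h\|_Y\le\|h\|_{L^1_tL^2}$.

We have $\int_t^{t+x}p^2\ge k^2(x+x^3/12)\ge k^2x^2/2$. Duhamel's formula therefore gives
$$\|w\|_X\lesssim\|w(\tau)\|+\|(\partial_t+\nu p^2+\Lambda)w\|_Y\qquad\text{for any }\Lambda(t,\zeta)\ge0. \tag{2.5}$$

**Lemma 1.** $\|B(v,w)\|_Y\lesssim L^2\nu^{-1/2}\|v\|_X\|w\|_X$ and $\|B(v,w)\|_{L^1L^2}\le T^3\|v\|_X\|w\|_X$.

*Proof.* First, $\|\langle p\rangle w\|_{L^2L^2}\lesssim\nu^{-1/2}\|w\|_X$. For $k_1\ne0$ we have $|b|\lesssim\langle p_2\rangle/p_1$. So for this part it suffices to show
$$\|1_{k\ne0}v/p\|_{L^2_tL^1_\zeta}\lesssim L^2\|v\|_X.$$
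By Cauchy–Schwarz, the region $p>T^2$ contributes $\lesssim T^{-2}\|pv\|_{L^2L^2}\lesssim\|v\|_X$. On the region $p\le T^2$,
$$\Big(\int\frac{|v|}p\Big)^2\le\int\frac1{|k|p}\int\frac{|k|}pD_v^2\lesssim L^2\int\frac{|k|}pD_v^2,$$
and we integrate in time using (2.3).

For $k_1=0$, use $\int D_v(0,\xi)\langle\xi\rangle^{-1}d\xi\lesssim\|v\|_X$. Combine it with $\|kw\|_Y\le\nu^{-1/2}\|w\|_X$, or with $\|kw\|_{L^1L^2}\le(T/\nu)^{1/2}\|w\|_X$. ∎

## 3. The background

Let $J=\log_2(K/\ell)$. Define frequencies $l_j$, amplitudes $\alpha_j$ and multiplicities $n_j$ by
$$(l_0,\alpha_0,n_0)=(1,a,K),\qquad l_j=4^j\ell,\quad\alpha_j=e^{-\sqrt{l_j}},\quad n_j=\frac K{2^j\ell}\quad(1\le j\le J).$$
Put $k_0=2K^2/\ell$ and $n=\sum_jn_j$. Then
$$n_jl_j=2^jK,\qquad \sum_jn_jl_j=k_0-K,\qquad K\le n\le K+K/\ell .$$

Fix a smooth even function $\chi\ge0$, supported in $[-1,1]$, with $\int\chi=1$. For $z\in\mathbb C^{J+1}$ with $|z_j|\le4$, set
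$$F^{(1)}=e^{-\nu\int_0^tp^2}\chi(\xi)\sum_jz_j\alpha_j1_{|k|=l_j},\qquad F^{(m)}=\sum_{i=1}^{m-1}\int_0^te^{-\nu\int_\tau^tp^2}B(F^{(i)},F^{(m-i)})\,d\tau.$$
Our background is $F=\sum_{m\le2K}F^{(m)}$. It is a polynomial in $z$, is real for real $z$, and is supported in $\{|k|\le K^3,\ |\xi|\le2K\}$. Define
$$\mathcal R=B(F,F)-(\partial_t+\nu p^2)F,\qquad \mathcal Lw=B(w,F)+B(F,w),$$
$$\Theta(t,\zeta)=a\langle p\rangle\langle t\rangle^{-2}+(a\langle t\rangle^{-1}+a^2)|k|.$$

**Lemma 2.** On $[0,T]$ we have $\|\mathcal R\|_{L^1L^2}\le e^{-KL/10}$. There is a function $\Psi\ge0$, supported in $|\xi|\le2K$, with $\int\langle\zeta\rangle e^{|k|/K+|\xi|}\Psi\lesssim1$, such that
$$|B(w,F)(\zeta)|\lesssim\int\Psi(\zeta-\zeta')\Big(1_{k\ne k'}\frac{at|k'|}{p'^2}+\frac a{\langle p'\rangle}\Big)|w(\zeta')|\,d\zeta', \tag{3.1}$$
$$|B(F,w)(\zeta)|\lesssim\int\Psi(\zeta-\zeta')\min\big(\Theta(t,\zeta),\Theta(t,\zeta')\big)|w(\zeta')|\,d\zeta', \tag{3.2}$$
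$$|\mathcal Lw(\zeta)|\lesssim a\langle\xi\rangle\int\Psi(\zeta-\zeta')\Big(\frac{|k'|}{p'^2}+\frac1{\langle t\rangle^2}\Big)|w(\zeta')|\,d\zeta'\quad\text{if }k=0. \tag{3.3}$$

*Proof.* The weight $\varpi=(1+|\zeta|)^3e^{|k|/K+|\xi|}$ is submultiplicative. Write $f^*=\sup_t|f|$ and
$$[f]=\big\|\varpi\,(1+T^{3/4}1_{k=0}\langle\xi\rangle^{-1})f^*\big\|_{L^1\cap L^2}.$$
Since $l_j/K\le\sqrt{l_j/\ell}$ and $\sqrt{l_j}\ge2^jL^2$ for $j\ge1$, we have $[F^{(1)}]\lesssim a$.

For inputs in the support above, $\int_0^T|b|\,dt$ is:

- $O(K^4)$ if $k_1\ne0$;
- $O(TK^3/\langle\xi_1\rangle)$ if $k_1=0$;
- $O(\langle\xi\rangle)$ if $k=0$.

By (2.2) and Young's inequality, the bilinear Duhamel operator has norm $\lesssim T^{3/4}$ for $[\cdot]$. There are at most $4^{m-1}$ binary trees with $m$ leaves, so
$$[F^{(m)}]\lesssim a(CaT^{3/4})^{m-1}\le aT^{-(m-1)/12}.$$
Thus $[F]\lesssim a$. The residual contains only terms of order greater than $2K$, which gives its bound. Since $F^{(1)}$ has no zero mode, the third kernel bound also gives
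$$\|\varpi\,1_{k=0}\langle\xi\rangle^{-1}F^*\|_{L^1\cap L^2}\lesssim a^2. \tag{3.4}$$

Take $\Psi=a^{-1}\langle\zeta\rangle^2F^*+a^{-2}1_{k=0}\langle\xi\rangle^{-1}F^*$. Then (3.1)–(3.3) follow from (2.4), using $p\le|\zeta|+|k|t$ and, for $k\ne0$, $p\gtrsim|k|\langle t\rangle/\langle\xi\rangle$. ∎

We will study the linear problem
$$\partial_tw+\nu p^2w=\mathcal Lw+h. \tag{3.5}$$
On sufficiently short intervals, $\mathcal L:X\to Y$ has small norm. So (3.5) is uniquely solvable in $X$, and the solution is holomorphic in $z$.

## 4. Upper bounds

Let $\rho(t,\zeta)=at|k|p^{-2}1_{p\le t/4}$. This weight acts only on a mode near its critical time $\xi/k$, and $\int_0^T\rho\,dt\le\pi aT$.

**Lemma 3 (unbalanced estimate).** Let $w$ solve (3.5) on $I=[\tau,\tau']\subset[t_0,T]$, with complex $|z_j|\le4$. Let $\Lambda(t,\xi)\ge0$ be bounded, with $|\partial_\xi\Lambda|\le1/T$. Put
$$A=e^{-\int_\tau^t\Lambda},\qquad v=Aw,\qquad d=\|w(\tau)\|+\|Ah\|_Y,\qquad E(\zeta)=\int_I\rho|v|\,dt .$$

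(i) We have $\|v\|_X\lesssim aT\,d+\|E\|$.

(ii) There is an absolute constant $\Lambda_0\ge1$ such that $\|v\|_X\lesssim(aT)^2d$, provided
$$ax\,e^{-\int_t^{t+x}\Lambda(t',\xi)dt'}\le\Lambda_0^{-1}\quad\text{whenever }t,\,t+x\in I\text{ and }8|\xi|x\ge t^2. \tag{4.1}$$
In particular, the constant $\Lambda=\Lambda_0a$ is allowed.

*Proof.* Conjugation by $A$ multiplies the kernels by at most $e^{|\xi-\xi'|}$, which we absorb in $\Psi$. Write $|A\mathcal Lw|\lesssim S_1+S_2$, where
$$S_1=\int\Psi(\zeta-\zeta')1_{k\ne k'}\rho(t,\zeta')|v(t,\zeta')|\,d\zeta',\qquad\text{so that }\|S_1\|_Y\lesssim\|E\|.$$
The remainder $S_2$ has three parts.

- The other terms of (3.1) with $k'\ne0$ have coefficient $\lesssim a|k'|/p'$. They contribute $\lesssim aL\|v\|_X$.
- The term (3.2) contributes $\lesssim\big(at_0^{-2}T^{1/2}+a/t_0+a^2\big)\nu^{-1/2}\|v\|_X$.
- By (3.3), $\|\langle\xi\rangle^{-1}\sup_t|v(t,0,\xi)|\|_{L^2_\xi}\lesssim d+a\|v\|_X$. So the terms of (3.1) with $k'=0$ contribute $\lesssim aT(d+a\|v\|_X)$.

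By (2.2) and $\nu^{-1/2}=L^3T^{3/2}$, these bounds give
$$\|S_2\|_Y\lesssim aT\,d+o(1/K)\|v\|_X .$$
Now (2.5) proves (i).

For (ii), insert Duhamel's formula for $v$ in the definition of $E$:
$$E\lesssim aT\Big(|v(\tau)|+\int_I(S_2+|Ah|)\,dt\Big)+\int_Im\,S_1\,dt,\qquad m(t,\zeta)=\int_t^{\tau'}\rho(t',\zeta)e^{-\int_t^{t'}\Lambda}dt'.$$
We claim that $m\le6\pi/\Lambda_0$ on the support of $S_1$. We may assume $k\ne0$. On that support,
$$|\xi-kt|\ge t-t/4-2K\ge t/2.$$
If $\rho(t+x,\zeta)\ne0$, then $|\xi-k(t+x)|\le(t+x)/4$. This forces $x\ge t/(5|k|)$ and $|k|t\le\frac43|\xi|$. Hence $8|\xi|x\ge t^2$ and $(t+x)/|k|\le6x$. The claim follows from (4.1) and $\int k^2p^{-2}dt=\pi$.

Consequently,
$$\|E\|\lesssim(aT)^2d+o(1)\|v\|_X+\Lambda_0^{-1}\|E\|.$$
Take $\Lambda_0$ large and use (i). ∎

**Lemma 4 (early times).** For real $z$, a solution of (3.5) on $[0,t_0]$ satisfies $\|w\|_X\le T^C(\|w(0)\|+\|h\|_{L^1L^2})$.

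*Proof.* The operator $B(F,\cdot)$ is transport by a real divergence-free field, so it drops out of the energy identity for $\hat w=w/\varkappa$. On the set where $\varkappa\ne1$, (3.3) bounds $\mathcal Lw$ in $L^2$ by $Ca\|w\|$. For $t\le1$, the operator $B(\cdot,F)$ has norm $\lesssim a$.

Now consider $I=[\tau,2\tau]\cap[0,t_0]$ with $\tau\ge1$. Let
$$\Omega=\{|k|\le2\tau,\ |\xi|\le3\tau^2\},\qquad U=\sup_I\|w\|,\qquad Z=\|1_\Omega\sup_I|w|\|.$$
In the first term of (3.1), the part with $p'\ge t/4$ or $|\zeta-\zeta'|\ge\tau$ has operator norm $\lesssim a$. So does the second term. In the remaining part both $\zeta$ and $\zeta'$ lie in $\Omega$, and the coefficient has time integral $\lesssim a\tau$. The energy identity therefore gives
$$U^2+\nu\|p\hat w\|_{L^2L^2}^2\lesssim\|w(\tau)\|^2+a\tau(U^2+Z^2)+U\|h\|_{L^1L^2}.$$
Since $\Theta\lesssim a$ on $\Omega$, Duhamel's formula gives
$$Z\lesssim\|w(\tau)\|+a\tau(U+Z)+\|h\|_{L^1L^2}.$$

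As $at_0=o(1)$, each of the $O(L)$ dyadic intervals costs a constant factor. This bounds $\|w\|_{L^\infty L^2}$ and $\|pw\|_{L^2L^2}$, hence also $\|\mathcal Lw\|_{L^1L^2}$, with a loss $T^C$. Conclude by (2.5). ∎

## 5. Linear growth

Let $g_z$ solve (3.5) on $[t_0,T]$, with $h=0$ and $g_z(t_0)=1_{k=k_0}\chi(\xi-\eta)$. Define the holomorphic function
$$H(z)=\int_{|\xi-\eta|\le3K}g_z(T,K,\xi)\,d\xi .$$
Let $H_{\mathbf n}$ be its Taylor coefficient of $z_0^{n_0}\cdots z_J^{n_J}$ at the origin.

**Lemma 5.** $|H_{\mathbf n}|\ge(G/2)^Ke^{-o(K)}$.

*Proof.* **The expansion.** Iterate Duhamel's formula. Each factor $z_j$ shifts $k$ by $\pm l_j$. Since $k_0-K=\sum n_jl_j$, every shift must be negative. A term of $H_{\mathbf n}$ is therefore specified by three choices:

- a word $(r_1,\dots,r_n)$ containing each $l_j$ exactly $n_j$ times;
- a division of the word into consecutive blocks, one for each application of $\mathcal L$;
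- a binary tree on each block, coming from the definition of $F$.

Each term carries the factor $\prod\alpha_j^{n_j}$ and is integrated against the probability measure $\prod_{i=0}^n\chi(\xi_i)d\xi_i$.

Fix a word and the $\xi_i$. Put
$$\theta_i=(-r_i,\xi_i),\qquad\zeta_i=(k_i,\eta_i)=(k_0,\eta+\xi_0)+\theta_1+\dots+\theta_i,$$
$$\tau_i=\frac{\eta_{i-1}}{k_{i-1}},\qquad c_i=r_i\eta_{i-1}+k_{i-1}\xi_i=r_i\eta(1+o(1)),\qquad\gamma_i=\frac{\pi c_i}{k_{i-1}^2}.$$
If all blocks are single letters, the term is
$$(-1)^n\int_{t_0<t_1<\dots<t_n<T}e^{-\nu V}\prod_ic_i\big(p_{t_i}(\zeta_{i-1})^{-2}-p_{t_i}(\theta_i)^{-2}\big)\,dt_1\cdots dt_n, \tag{5.1}$$
where, with $t_{n+1}=T$,
$$V=\sum_{i=1}^n\int_0^{t_i}p_t(\theta_i)^2dt+\sum_{i=0}^n\int_{t_i}^{t_{i+1}}p_t(\zeta_i)^2dt .$$
Direct differentiation gives
$$\partial_{t_i}V=2k_{i-1}\big[(r_it_i+\xi_i)(t_i-\tau_i)+r_i\big]. \tag{5.2}$$
So $V$ is a sum of functions of one variable. Its minimum $V_*$ on $[t_0,T]^n$ is attained where each $t_i$ is within $1$ of the critical time $\tau_i$.

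Put $W=e^{-\nu V_*}\prod\gamma_i>0$. We claim that the sum of all terms for this word is $(-1)^nW(1+o(1))$, uniformly in the word and the $\xi_i$.

**Single letters.** We have $\tau_1\gtrsim T/K\gg t_0$, $\tau_{i+1}-\tau_i\gtrsim T/K^3$ and $T-\tau_n\gtrsim T/K$. Hence the windows $|t_i-\tau_i|\le KL$ are disjoint, ordered and contained in $[t_0,T]$.

By (5.2), on the product of these windows
$$\nu(V-V_*)\lesssim n\nu k_0\eta(KL)^2=o(1).$$
The integral of $c_ip(\zeta_{i-1})^{-2}$ equals $\gamma_i$ over $\mathbb R$, and $\gamma_i(1-O(1/(KL)))$ over the window. So the positive integrand $e^{-\nu V}\prod c_ip(\zeta_{i-1})^{-2}$ has integral $W(1+o(1))$.

Since $\int_{t_0}^\infty p(\theta_i)^{-2}dt\le2/t_0$, the rest of (5.1) is at most
$$W\big((1+k_0^2/t_0)^n-1\big)=o(W),$$
because $K^5=o(t_0)$.

**Longer blocks.** The vectors $(-r_i,\xi_i+r_it)$ have pairwise nonnegative inner products, because $|\xi_i|\le r_i$. Thus $p(\sum\theta_i)^2\ge\sum p(\theta_i)^2$. The viscous factor of any term is therefore at most $e^{-\nu V}$, evaluated with equal times within each block. In particular, it is at most $e^{-\nu V_*}$.

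Consider a block of $q\ge2$ letters. Every partial sum of its frequencies satisfies $|\xi|\le|k|\le k_0$. So each of the $q-1$ vertices of its tree has time integral at most $2\pi k_0\lesssim K^2$.

The vertex joining the block to the packet has time integral $\lesssim\sum_{\rm block}\gamma_i$. Since every $\gamma_i\gtrsim T/K^3$, the block, summed over trees, contributes at most
$$(CK^5/T)^{q-1}\prod_{\rm block}\gamma_i.$$
All divisions with a longer block therefore contribute at most
$$2W\big((1+CK^5/T)^n-1\big)=o(W),$$
because $K^6=o(T)$. This proves the claim.

**One word suffices.** All words contribute with the same sign. Keep only the word whose letters are in decreasing order. In it, the letter $l_j$ is used while $2^jK<k_{i-1}\le2^{j+1}K$, so $\tau_i\lesssim2^{-j}T$.

Evaluate $V$ at $t_i=\tau_i$. We have $p(\zeta_0)\lesssim\eta$ before $\tau_1$, and $p(\zeta_i)\lesssim r_i\tau_i$ on $[t_i,t_{i+1}]$, an interval of length $\lesssim\tau_i$. Therefore
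$$\nu V_*\lesssim\nu\eta^2\tau_1+\nu\sum_ir_i^2\tau_i^3\lesssim\nu T^3K\ell(J+1)\lesssim K/L.$$
The $K$ letters equal to $1$ have $a\gamma_i\ge G/2$. The other letters have $\gamma_i\ge1$, and
$$\prod_{j\ge1}\alpha_j^{n_j}=e^{-JK/\sqrt\ell}=e^{-o(K)}.$$
This proves the lemma. ∎

The next lemma is a variant of V. Markov's coefficient inequality.

**Lemma 6.** Suppose $|H|\le e^Q$ on $\{|z_j|\le4\}$, with $Q\ge K$. Suppose also $|H|\le S$ on $[-1,1]^{J+1}$, with $S\ge1$. Then
$$|H_{\mathbf n}|\le S\,e^K(Q/K)^n(4Q/K)^{J+1}.$$

*Proof.* Expand $H=\sum_mh_m\prod_jT_{m_j}(z_j)$ in Chebyshev polynomials, and put $x=K/Q\le1$. Substitute $z_j=(w_j+w_j^{-1})/2$. Cauchy's estimates on $|w_j|=1$ and on $|w_j|=e^2$ give
$$|h_m|\le2^{J+1}\min(S,e^{Q-2|m|})\le2^{J+1}Se^{K-2x|m|}.$$
Chebyshev's equation gives $T_m^{(i+2)}(0)=(i^2-m^2)T_m^{(i)}(0)$. So the coefficient of $z^i$ in $T_m$ has modulus at most $m^i/i!\le x^{-i}e^{xm}$. Finally, sum over $m$ using $\sum_me^{-x|m|}\le(2/x)^{J+1}$. ∎

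**Proposition 7.** For a suitable absolute $G$, there are $z\in[-1,1]^{J+1}$ and a real solution $g$ of (3.5) on $[0,T]$, with $h=0$, such that
$$\operatorname{supp}g(0)\subset\{|\zeta|\le2\eta\},\qquad\|g(0)\|=1,\qquad\|g(T)\|\ge e^{2K}.$$

*Proof.* **Step 1: growth from time $t_0$.** Put $\epsilon=e^{-5}/(\Lambda_0+2)$. For $t\le\epsilon T$, let $\Lambda=\Lambda_0a$. For $t>\epsilon T$, let $\Lambda=\epsilon a$ on $|\xi|\le2\eta$ and $\Lambda=\Lambda_0a$ on $|\xi|\ge3\eta$, interpolating linearly in between.

Condition (4.1) is immediate if $|\xi|\ge3\eta$ or $t+x\le\epsilon T$. Otherwise, $x\ge\epsilon T/2$ or $t\ge\epsilon T/2$, and in both cases $ax\ge\epsilon^2G/96$. Fix $G\ge e^5$ so large that
$$ye^{-\epsilon y}\le\Lambda_0^{-1}\quad\text{for all }y\ge\epsilon^2G/96.$$
Then (4.1) holds in all cases.

For $|\xi|\le2\eta$ we have $\int_{t_0}^T\Lambda\le(\Lambda_0+1)\epsilon GK$. So Lemma 3 gives $|H|\le e^Q$ on $\{|z_j|\le4\}$, with $Q=e^{-5}GK$. Lemmas 5 and 6 now imply
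$$\max_{[-1,1]^{J+1}}|H|\ge(e^4/2)^Ke^{-o(K)}\ge e^{3K}.$$
Fix a maximizer $z$.

**Step 2: data at time zero.** As in [DM], we go backward from the prescribed packet. Because of viscosity we first truncate in frequency. Let
$$\Omega=\{|k|\le K^2L,\ |\xi-\eta|\le K^2L\}.$$
On $[0,t_0]$, solve the ordinary differential equation in $L^2(\Omega)$
$$\partial_t\tilde g+\nu p^2\tilde g=1_\Omega\mathcal L\tilde g,\qquad\tilde g(t_0)=g_z(t_0).$$
For $t\le t_0$ we have $p\asymp\eta$ on $\Omega$. Hence $B(\cdot,F)$ has norm $\lesssim a$ there, while the truncated transport operator is skew-adjoint. Since $\nu\eta^2t_0=o(K)$, we get $\|\tilde g(t)\|\le e^{o(K)}$.

Repeat this energy estimate with the weight $\mu=e^{(|k|+|\xi-\eta|)/K}$. By (3.2), conjugation by $\mu$ changes the transport operator by an operator of norm $\lesssim K^{-1}\sup_\Omega\Theta$. The time integral of this quantity is $\lesssim a\eta/K=GK$. Thus $\|\mu\tilde g(t)\|\le e^{CGK}$.

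Since $\mu\ge e^{KL}$ outside $\Omega$, it follows that
$$\|1_{\Omega^c}\mathcal L\tilde g\|_{L^1L^2}\le T^Ce^{CGK-KL}.$$
Let $g$ solve the untruncated equation with $g(0)=\tilde g(0)$. Lemmas 4 and 3 give
$$\|g(T)-g_z(T)\|\le T^Ce^{CGK-KL}=o(1).$$
Hence $\|g(T)\|\ge e^{3K-o(K)}\|g(0)\|$. Take the real or imaginary part in physical space and normalize. ∎

## 6. Proof of the theorem

Fix $z$ and $g$ as in Proposition 7. Constants may now depend on $G$.

### An integral equation

Let $\mathcal B(v,w)$ and $r_0$ solve (3.5) with zero data and with forcing $B(v,w)$ and $\mathcal R$ respectively. Then $f=F+w$ solves the nonlinear equation, with datum $F(0)+\vartheta g(0)$, if
$$w=\vartheta g+r_0+\mathcal B(w,w). \tag{6.1}$$

For $t_0\le t\le T$, put
$$|w|_t=M\big(T^{C_1}\|w\|_{X[0,t_0]}+\|w\|_{X[t_0,t]}\big),\qquad M=C_2K^2L^2\nu^{-1/2},\qquad\bar\Lambda=2\Lambda_0a .$$
For large constants $C_1,C_2$ we have
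$$|\mathcal B(v,w)|_t\le\sup_{t_0\le\tau\le t}e^{\bar\Lambda(t-\tau)}|v|_\tau|w|_\tau. \tag{6.2}$$
To see this on $[0,t_0]$, use Lemmas 1 and 4; the factor $T^{C_1}$ absorbs the polynomial loss. On $[t_0,t]$, use Lemma 3(ii) with $\Lambda=\Lambda_0a$, apply Lemma 1 on intervals of length $1/a$, and sum a geometric series.

The same lemmas give
$$|g|_t\le T^Ce^{\bar\Lambda t},\qquad |r_0|_T\le e^{-KL/20}.$$

### Choice of time and amplitude

Fix an integer $N\ge2\Lambda_0G$, so that $\bar\Lambda T\le NK$. Define
$$g_1=g,\qquad g_i=\sum_{j=1}^{i-1}\mathcal B(g_j,g_{i-j}),\qquad\Gamma(t)=\max_{1\le i\le N}|g_i|_t^{1/i}.$$
Let $t_*$ maximize $e^{-\bar\Lambda t/N}\Gamma(t)$ on $[t_0,T]$. Put $\Gamma_*=\Gamma(t_*)$ and $q(t)=e^{-\bar\Lambda(t_*-t)/N}$. Then
$$\Gamma_*\ge e^{-K}\Gamma(T)\ge e^K,\qquad\Gamma(t)\le\Gamma_*q(t)\quad(t\le t_*).$$
Induction in (6.2) gives $\Gamma(t)\lesssim T^Ce^{\bar\Lambda t}$. Hence $\bar\Lambda t_*\ge K/2$, and so $t_*\asymp T$.

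Take $\vartheta=x/\Gamma_*$, where $x$ is real, $|x|\le x_0$, and $x_0$ is a small constant. The polynomial $w_N=\sum_{i\le N}\vartheta^ig_i$ satisfies $|w_N|_t\le2x_0q(t)$ for $t\le t_*$. For $r=w-w_N$, equation (6.1) reads
$$r=r_0+\sum_{\substack{i,j\le N\\ i+j>N}}\vartheta^{i+j}\mathcal B(g_i,g_j)+\mathcal B(w_N,r)+\mathcal B(r,w_N)+\mathcal B(r,r).$$
Use the norm $\|r\|_*=\sup_{t_0\le t\le t_*}q(t)^{-N}|r|_t$. By (6.2), the right side has norm at most
$$o(1)+N^2x_0^{N+1}+4x_0\|r\|_*+\|r\|_*^2 .$$
The corresponding difference estimate also holds. For small $x_0$, the contraction principle gives a solution with $\|r\|_*\le3N^2x_0^{N+1}$.

By the definition of $\Gamma_*$, one coefficient of the polynomial $x\mapsto w_N$ has $|\cdot|_{t_*}$-norm equal to $1$. Lagrange interpolation gives $x\in[-x_0,x_0]$ with $|w_N|_{t_*}\ge c_Nx_0^N$.

Fix $x_0$ so small that this dominates the remainder. Then
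$$c\le|w|_{t_*}\le1,\qquad|w|_{t_*/2}\le e^{-K/(4N)}. \tag{6.3}$$
The resulting real solution has $\omega,u\in L^\infty L^2$ and $\nabla\omega\in L^2L^2$. It is therefore the unique solution of (1.1) with its datum.

### Size of the datum

The main wave has $\mathcal N$-norm $\lesssim a$. The auxiliary waves have total norm $o(a)$, because $s<1/2$ and $\sqrt{l_j}\ge2^jL^2$. By (2.1), the packet $\vartheta g(0)$ has norm
$$\lesssim e^{-K+\lambda(2\eta)^s}\eta^\sigma\le e^{-K/2}\eta^\sigma=o(a).$$
Since $1/T=\nu^{1/3}L^2$, we obtain
$$\mathcal N(\omega_{in})\lesssim K/T\lesssim\nu^{\beta(s)}|\log\nu|^6 .$$

### Failure of inviscid damping

Let $I=[t_*/2,t_*]$. By (6.3), $\|w\|_{X(I)}\asymp1/M$. Apply Lemma 3(i) on $I$, with $\Lambda=0$ and $h=B(w,w)+\mathcal R$. Lemma 1 and (6.3) give $aT\,d=o(1/M)$. Therefore
$$\|w\|_{X(I)}\lesssim\|E\|.$$

For $P\ge1$ and $k\ne0$, we have $\int_{p>P}|k|p^{-2}dt\lesssim1/P$, and the set $\{t:p\le P\}$ has length at most $2P$. Hence
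$$\|E\|\lesssim aT\,P^{1/2}\,\|1_{p\le P}\,kp^{-2}w\|_{L^2(I;L^2)}+\frac{aT}P\|w\|_{X(I)}.$$
Choose $P=CK$ with $C$ large, and absorb the last term. There is then a time $t_\nu\in I$ with
$$\|1_{p\le P}\,kp^{-2}w(t_\nu)\|\gtrsim M^{-1}K^{-3/2}T^{-1/2}\asymp T^{-2}K^{-7/2}L^{-5}\ge T^{-2}K^{-5}. \tag{6.4}$$

If $k\ne0$ and $p\le P$, then $|\xi|\ge t_\nu/2>2K$. So $F$ vanishes at these frequencies, and $w=f$ there. Also, $|k|p^{-2}|f|$ is the modulus of the Fourier transform of $u^y$ in the moving frame. Thus
$$t_\nu^2\|u^y(t_\nu)\|_{L^2}\gtrsim K^{-5}\gtrsim\nu^{\frac{5s}{3-3s}}|\log\nu|^{-20}.$$

### Growth of the profile

The frequencies in (6.4) satisfy $|\xi|\gtrsim T$. Therefore
$$\|\omega(t_\nu,x+t_\nu y,y)\|_{H^3}\gtrsim TK^{-5}\to\infty. \tag{6.5}$$
Suppose that $\sup_{t\le t_\nu}\|\omega(t,x+ty+\Phi,y)\|_{H^{11}}$ stayed bounded along a sequence $\nu\to0$. Then $\|\bar\omega\|_{H^{11}}\lesssim1$. By (3.4) and (6.3), we also have $\|\bar u^x\|_{L^2}\lesssim a^2+1/M\lesssim T^{-3/2}$. Consequently,
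$$\|\Phi\|_{L^2}\lesssim T^{-1/2},\qquad\|\Phi\|_{H^{12}}\lesssim T.$$
Interpolation gives $\|\Phi\|_{H^4}\lesssim1$. The shift $x\mapsto x-\Phi$ is then uniformly bounded on $H^3$, which contradicts (6.5). This completes the proof. ∎
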